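\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Pm}{\mathcal P^-_{\lambda,\Lambda}}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Parabolic Harnack in the optimal range]{Harnack inequality for fully nonlinear parabolic equations in the optimal range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35K55, 35K65, 35K67, 35B65}

\begin{abstract}
We study fully nonlinear parabolic equations of $p$-Laplace type in nondivergence form, with $p>1$ and with no continuity assumption on the coefficients. Arya and Julin proved intrinsic Harnack and weak Harnack inequalities for $p>2$. We show that these hold in the class with ellipticity constants $\lambda\le\Lambda$ if and only if $(2-p)(n-1)\Lambda<2\lambda$. The constants are stable as $p\to2$, and for $p<2$ the Harnack inequality needs no waiting time. We also prove H\"older continuity for every $1<p<2$, including the range where the Harnack inequality fails.
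\end{abstract}
\maketitle

\section{Introduction and the statement of the main results}

We study the equation
\begin{equation}\label{maineq}
\p_t u-F(D^2u,Du,x,t)=0\qquad\text{in }U_T=U\times(0,T],
\end{equation}
where $U\subset\R^n$ is open. We fix $p>1$ and $0<\lambda\le\Lambda$, and assume that for every $\xi\ne0$ we have $F(0,\xi,x,t)=0$ and
\begin{equation}\label{ell}
\lambda|\xi|^{p-2}\Tr(N)\le F(M+N,\xi,x,t)-F(M,\xi,x,t)\le\Lambda|\xi|^{p-2}\Tr(N)
\end{equation}
whenever $M,N$ are symmetric and $N\ge0$. No continuity in $(\xi,x,t)$ is required. The equation is degenerate for $p>2$ and singular for $p<2$, and solutions are understood in the viscosity sense of Definition \ref{def:visco}. The class contains
\begin{equation}\label{model}
\p_tu=|Du|^{p-2}\Tr\Big(\Big(I+(q-2)\frac{Du\otimes Du}{|Du|^2}\Big)D^2u\Big),\qquad q>1,
\end{equation}
which for $q=p$ is the $p$-parabolic equation.

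Arya and Julin \cite{AJ} proved the intrinsic Harnack and weak Harnack inequalities for \eqref{maineq} when $p>2$. Singular equations behave differently, since their solutions may become extinct in finite time. Already for the $p$-parabolic equation the Harnack inequality requires $p>\frac{2n}{n+1}$. We determine the exact range for the class \eqref{ell}. The critical exponent is
\[
p_*=\max\Big\{1,\ 2-\frac{2\lambda}{(n-1)\Lambda}\Big\}\qquad(p_*=1\text{ if }n=1).
\]
As in \cite{AJ}, we use the cylinders $Q_\rho(\theta)=B_\rho\times(-\theta\rho^p,\theta\rho^p)$,
\[
Q_\rho^-(\theta)=B_\rho\times(-\theta\rho^p,0]\quad\text{and}\quad Q_\rho^+(\theta)=B_\rho\times[0,\theta\rho^p).
\]
\emph{A constant is called universal if it is determined by $n$, $p$, $\lambda$ and $\Lambda$.}

We begin with the estimate for supersolutions.

\begin{thrm}\label{thm:weak}
Let $p>p_*$. There are universal $\eps,c,C>0$ with the following property. Let $u\ge0$ be a supersolution of \eqref{maineq} with $u(x_0,t_0)>0$, and set $\theta=(c/u(x_0,t_0))^{p-2}$. If $(x_0,t_0)+Q^-_{3\rho}(\theta)\subset U_T$, then
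\[
\Big(\frac1{|Q|}\int_Qu^\eps\Big)^{1/\eps}\le Cu(x_0,t_0),\qquad Q=(x_0,t_0-\theta\rho^p)+Q^-_\rho(\theta).
\]
\end{thrm}

For solutions we obtain pointwise bounds.

\begin{thrm}\label{thm:harnack}
Let $p>p_*$. There are universal $0<c_1\le c_2$ and $C>1$ with the following property. Let $u\ge0$ be a solution of \eqref{maineq} with $u(x_0,t_0)>0$, and set $\theta_i=(c_i/u(x_0,t_0))^{p-2}$. If $(x_0,t_0)+Q^-_{3\rho}(\theta_1)\subset U_T$, then
\[
\sup_{Q^-}u\le Cu(x_0,t_0),\qquad Q^-=(x_0,t_0-\theta_1\rho^p)+Q^-_\rho(\theta_1).
\]
If $(x_0,t_0+2\theta_2\rho^p)+Q^-_{4\rho}(\theta_2)\subset U_T$, then
\[
\inf_{Q^+}u\ge\frac1Cu(x_0,t_0),\qquad Q^+=(x_0,t_0+\theta_2\rho^p)+Q^+_\rho(\theta_2).
\]
The constants here and in Theorem \ref{thm:weak} can be chosen independent of $p$ when $p$ ranges over a compact subset of $(p_*,\infty)$.
\end{thrm}

In the singular case the waiting times can be removed.

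\begin{thrm}\label{thm:elliptic}
Let $p_*<p<2$, and let $u$ and $\theta_1$ be as in Theorem \ref{thm:harnack}. There are universal $\sigma_0,C>0$ such that, if $(x_0,t_0)+Q^-_{4\rho}(\theta_1)\subset U_T$, then
\[
\frac1Cu(x_0,t_0)\le u\le Cu(x_0,t_0)\qquad\text{in }\ U_T\cap\big((x_0,t_0)+Q_\rho(\sigma_0\theta_1)\big).
\]
\end{thrm}

The range is optimal, and the critical exponent itself is excluded.

\begin{thrm}\label{thm:sharp}
Let $1<p\le p_*$. There is an operator $F=F(M,\xi)$ satisfying \eqref{ell} for which the estimate of Theorem \ref{thm:weak} and each of the two estimates of Theorem \ref{thm:harnack} fail, for every choice of the constants.
\end{thrm}

In contrast, H\"older continuity and a Harnack inequality of power type hold in the whole singular range.

\begin{thrm}\label{thm:holder}
Let $1<p<2$. There are universal $\alpha\in(0,1)$ and $C>1$ with the following property. Let $\omega>0$ and $\theta=\omega^{2-p}$, and let $u$ be a solution of \eqref{maineq} in $(x_0,t_0)+Q^-_{4\rho}(\theta)$ with oscillation at most $\omega$. Then
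\[
|u(x,t)-u(y,s)|\le C\omega\Big(\frac{|x-y|+(|t-s|/\theta)^{1/p}}{\rho}\Big)^\alpha
\]
for all $(x,t),(y,s)\in(x_0,t_0)+Q^-_\rho(\theta)$. If in addition $0\le u\le\omega$, then
\[
\sup_{B_{\rho/2}(x_0)}u(\cdot,t_0)\le C\omega^{1-\alpha}\Big(\inf_{B_{\rho/2}(x_0)}u(\cdot,t_0)\Big)^\alpha.
\]
\end{thrm}

For a particular operator the range in the first three theorems may be larger.

\begin{rmrk}\label{rem:kappa}
Suppose that $\kappa\ge0$ is such that
\begin{equation}\label{kappa}
F\big(s\,(\kappa\,e\otimes e-(I-e\otimes e)),\xi,x,t\big)\ge0\qquad\text{for all }s>0,\ \xi\neq0,\ e=\xi/|\xi|.
\end{equation}
Then Theorems \ref{thm:weak}--\ref{thm:elliptic} hold with the condition $p>p_*$ replaced by
\begin{equation}\label{range}
p>1,\qquad(2-p)\kappa<2,
\end{equation}
and with constants depending also on $\kappa$. We prove them in this form. By \eqref{ell} one may always take $\kappa=\kappa_0:=(n-1)\Lambda/\lambda$, and then \eqref{range} reads $p>p_*$. For \eqref{model} one may take $\kappa=\frac{n-1}{q-1}$, which for $q=p$ gives $p>\frac{2n}{n+1}$.
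\end{rmrk}

For equations in divergence form, the degenerate Harnack theory is due to DiBenedetto \cite{Di}, to DiBenedetto, Gianazza and Vespri \cite{DGV1} and to Kuusi \cite{Ku}. In the singular case, H\"older continuity was proved by Chen and DiBenedetto \cite{CD}. The Harnack inequality for $p>\frac{2n}{n+1}$ was proved in \cite{DK} for the model equation and in \cite{DGV2} for measurable coefficients; see also \cite{DGV3}. Our results are nondivergence counterparts of the latter works.

In nondivergence form, the case $p=2$ is the theorem of Krylov and Safonov \cite{KS} and of Wang \cite{W1}. For $p>2$, Theorems \ref{thm:weak} and \ref{thm:harnack} are those of \cite{AJ}, and what we add there is the stability as $p\downarrow2$. For $p<2$, the closest results concern the equation \eqref{model}. Building on \cite{PV}, Kurkinen, Parviainen and Siltakoski \cite{KPS} and Kurkinen and Siltakoski \cite{KurS} proved the elliptic and the intrinsic Harnack inequality for it, exactly in the range \eqref{range} with $\kappa=\frac{n-1}{q-1}$. They also showed that this range is optimal, and \cite{KurS} has stable constants. The oscillation estimate behind \cite{KurS} is taken from \cite{IJS} and depends on the special form of the operator. The gradient estimates of \cite{LLY,JW} likewise concern operators $|Du|^{p-2}F(D^2u)$ that are independent of $(x,t)$. To our knowledge, neither a Harnack inequality nor a H\"older estimate was known for the class \eqref{ell} with $p<2$. We also mention \cite{BK}, where a range depending on $\Lambda/\lambda$ appears for anisotropic elliptic equations.

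\subsection{Outline of the proof}
When $p<2$, the intrinsic cylinders of a high level are thin in space, while positivity at a low level may disappear after a short time. We handle these two effects separately.

Proposition \ref{prop:ball} holds for every $p>1$. It says that if a supersolution exceeds $1$ on a set of density $\chi$, then at \emph{some} time it exceeds $\eta$ on a whole ball of radius $\eta$, where $\eta$ is a power of $\chi$. The proof uses the sliding method and the covering by paraboloids of Savin \cite{Sa} and Wang \cite{Wa}, with the test functions of \cite{AJ}. We argue by contradiction over a fixed finite number of levels, and the absence of such a ball keeps all the paraboloids small.

Proposition \ref{prop:propagation} is a version of the propagation of boundedness of \cite{AJ} with control of the exponent. If $u(0,0)$ is small, then at earlier times every ball of radius $r$ contains a point where $u\le L_0r^{-d}$, and we can arrange that $d(2-p)<p$. This is the only place where the restriction on $p$ enters. For $p<2$, an intrinsic cylinder of level $s$ and unit duration has radius $s^{-(2-p)/p}$. Hence the two propositions together force the superlevel sets to decay, and Theorems \ref{thm:weak} and \ref{thm:harnack} follow.

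Below the critical exponent, the ball given by Proposition \ref{prop:ball} might lose its positivity too early. To prove Theorem \ref{thm:holder} we therefore apply that proposition after an exponential change of variables, an idea we take from the expansion of positivity in \cite{DGV3}.

\section{Notations and Preliminaries}

We write $p'=p/(p-1)$ and $Q^-_\rho=Q^-_\rho(1)$. The symbols $D$ and $D^2$ refer to the space variables, and $|E|$ is the Lebesgue measure of $E$ in the relevant dimension. The letters $c,C$ denote positive universal constants which may change from line to line.

A function $\varphi$ \emph{touches $u$ from below at $(x_0,t_0)$} if $\varphi(x_0,t_0)=u(x_0,t_0)$ and $\varphi\le u$ at all nearby points with $t\le t_0$. Touching from above is defined symmetrically.

\begin{dfn}\label{def:visco}
A lower semicontinuous function $u:\Omega\to\R$, where $\Omega=U\times(T_1,T_2]$, is a supersolution of \eqref{maineq} if the following holds at every $(x_0,t_0)\in\Omega$.
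\begin{itemize}
\item[(i)] If $\varphi\in C^2$ touches $u$ from below at $(x_0,t_0)$ and $D\varphi(x_0,t_0)\ne0$, then $\p_t\varphi\ge F(D^2\varphi,D\varphi,x_0,t_0)$ at this point.
\item[(ii)] If $g(t)-K|x-x_0|^q$ touches $u$ from below at $(x_0,t_0)$, where $g\in C^2$, $K\ge0$ and $q>\max\{2,p'\}$, then $g'(t_0)\ge0$.
\end{itemize}
Subsolutions are upper semicontinuous and satisfy the reversed inequalities for test functions touching from above, with $g(t)+K|x-x_0|^q$ in {\rm(ii)}. A solution is both a subsolution and a supersolution.
\end{dfn}

The convention $t\le t_0$ is that of \cite{AJ}. Apart from it, Definition \ref{def:visco} uses fewer test functions than the standard definition of Ohnuma and Sato \cite{OS}. For $p>2$ it uses fewer test functions than \cite{AJ}.

We say that $(x_0,t_0)$ is a \emph{flat point} of a smooth function $\psi$ if $\psi(x,t)-g(t)$ vanishes to infinite order at $(x_0,t_0)$ for some smooth $g$. If $\psi$ touches a supersolution from below at a flat point, then $\p_t\psi\ge0$ there. This follows by applying (ii) to $g(t)-(t-t_0)^q-|x-x_0|^q$ with a large even $q$.

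Let $\Pm(M)=\lambda\sum_{e_i>0}e_i+\Lambda\sum_{e_i<0}e_i$, where $e_i$ are the eigenvalues of $M$. By \eqref{ell}, a supersolution of \eqref{maineq} is a supersolution of the extremal inequality
\begin{equation}\label{ext}
\p_tu-|Du|^{p-2}\Pm(D^2u)\ge0.
\end{equation}
If $u$ is a subsolution of \eqref{maineq} and $k\in\R$, then $k-u$ is a supersolution of \eqref{ext}.

\begin{rmrk}\label{rem:scaling}
For $M,r>0$, the transformation
\[
v(x,t)=M^{-1}u(x_0+rx,\ t_0+M^{2-p}r^pt)
\]
preserves \eqref{ext}. It turns \eqref{maineq} into an equation of the same type with the same $p,\lambda,\Lambda$ and $\kappa$.
\end{rmrk}

We fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,\frac12]$, $0<\zeta<1$ on $(\frac12,1)$ and $\zeta=1$ on $[1,\infty)$, such that $\zeta(s)=e^{-1/(s-1/2)}$ for $s>\frac12$ close to $\frac12$. Then $\zeta^{p-2}\zeta'$, extended by zero where $\zeta=0$, is continuous in $(s,p)\in\R\times(1,\infty)$.

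The constants in Sections \ref{s:measure}--\ref{s:harnack} are obtained in finitely many steps from bounds for $\zeta^{p-2}\zeta'$ and from Lemma \ref{lem:profile}. Each step is locally uniform in $p$, and this gives the last assertion of Theorem \ref{thm:harnack}.

\subsection{Example}
The following functions are Barenblatt type solutions of the $p$-parabolic equation in the fictitious dimension of \cite{PV}. Finite time extinction was used in \cite{KurS} to show optimality for \eqref{model}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sharp}}]
With $e=\xi/|\xi|$, let
\[
F(M,\xi)=|\xi|^{p-2}\big(\Lambda\Tr M-(\Lambda-\lambda)Me\cdot e\big).
\]
This operator satisfies \eqref{ell}, and on functions of $r=|x|$ it acts as $\lambda|u_r|^{p-2}(u_{rr}+\kappa_0u_r/r)$. Put
\[
m=\frac{p-1}{2-p},\qquad\beta=\frac p{2-p},\qquad\bar n=1+(p-1)\kappa_0,\qquad c_*=\frac{\lambda\beta^{p-1}}{m(p-1)}.
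\]
The assumption $1<p\le p_*$ gives $\bar n\ge\beta$.

For $\delta\in\R$ let $W=\delta a(t)+b(t)r^{p'}$ and $u_\delta=W^{-m}$, where $a,b>0$. Where $W>0$ and $r>0$ we have $|\p_ru_\delta|^{p-2}\p_ru_\delta=-(\beta b)^{p-1}rW^{-m}$, and therefore
\[
F(D^2u_\delta,Du_\delta)=-mc_*b^{p-1}W^{-m-1}\big(\bar n\delta a+(\bar n-\beta)br^{p'}\big).
\]
Thus $u_\delta$ solves the equation there if
\[
a'=c_*\bar n\,b^{p-1}a,\qquad b'=c_*(\bar n-\beta)b^p,\qquad a(0)=b(0)=1.
\]
If $\bar n=\beta$, then $b=1$ and $a=e^{c_*\bar nt}$, and we set $T_*=\infty$. Otherwise $b=(1-t/T_*)^{-1/(p-1)}$ and $a=b^{\bar n/(\bar n-\beta)}$ for $t<T_*$, where $1/T_*=(p-1)c_*(\bar n-\beta)$.

Let $\delta>0$. At $x=0$ no test function of Definition \ref{def:visco} touches $u_\delta$ from below, because $q>p'$. The condition for touching from above holds since $\p_tu_\delta\le0$. If $T_*<\infty$, we extend $u_\delta$ by zero for $t\ge T_*$. Since $u_\delta\le(\delta a)^{-m}=o(T_*-t)$, the extension is differentiable with vanishing differential for $t\ge T_*$. So $u_\delta$ is a nonnegative solution in all of $\R^{n+1}$. Up to a translation in time, all the inclusions required in the theorems therefore hold for a suitable $U_T$.

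For the upper bound in Theorem \ref{thm:harnack}, take $(x_0,t_0)=(e_1,0)$ and $\rho=2$. Then $0<u_\delta(e_1,0)\le1$, whereas $u_\delta(0,t)\ge\delta^{-m}$ for all $t\le0$. The bound fails as $\delta\downarrow0$.

For the lower bound, take $\delta=1$ and $(x_0,t_0)=(0,0)$. Then $u_1(0,0)=1$ and $u_1(x,t)\le|x|^{-\beta}$ for $t\ge0$. The bound fails as $\rho\to\infty$.

Finally, take $\delta=-\frac12$ and $k>2^m$. Let $v_k=\min\{k,W^{-m}\}$ where $W>0$ and $v_k=k$ elsewhere. This is a continuous supersolution in $\R^n\times(-\infty,0]$: it is a classical solution with nonzero gradient where $v_k<k$, and it attains its maximum at all other points. We have $v_k(e_1,0)=2^m$, while $v_k=k$ on the open set $\{W<0\}$, which contains the axis $x=0$. With $(x_0,t_0)=(e_1,0)$ and $\rho=2$, the cylinder $Q$ of Theorem \ref{thm:weak} does not depend on $k$, and $\int_Qv_k^\eps\to\infty$ as $k\to\infty$.
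\end{proof}

\section{Basic measure estimate}\label{s:measure}

In this section $p>1$ is arbitrary. Lemma \ref{lem:ABP} is essentially \cite[Lemma 3.2]{AJ}. We include a proof because the critical points need care in the singular case. It treats time and space separately, and the time direction is controlled by the next lemma.

\begin{lemma}\label{lem:time}
Let $u$ be a supersolution of \eqref{ext} in a domain containing $\bar B_R(y)\times[t_1,t_2]$, and assume $u\ge0$ on this cylinder. Let $b>0$ and $h\le bR^{p'}$. If $u(x,t_1)\ge h-b|x-y|^{p'}$ in $\bar B_R(y)$, then
\[
u(x,t)\ge h-b|x-y|^{p'}-C_0b^{p-1}(t-t_1)\qquad\text{in }\bar B_R(y)\times[t_1,t_2],
\]
where $C_0$ is universal.
\end{lemma}

\begin{proof}
For $\delta>0$ let $\phi(r)=p'\int_0^r\zeta(s/\delta)s^{p'-1}ds$. Then $0\le r^{p'}-\phi(r)\le\delta^{p'}$. Moreover, since $(p'-1)(p-2)=2-p'$, we have $(\phi')^{p-2}(|\phi''|+\phi'/r)\le C$ wherever $\phi'>0$, with $C$ independent of $\delta$. Hence, for a universal $C_0>0$, the function
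\[
\psi(x,t)=h-b\delta^{p'}-b\phi(|x-y|)-C_0b^{p-1}(t-t_1)
\]
satisfies $\p_t\psi<|D\psi|^{p-2}\Pm(D^2\psi)$ where $D\psi\ne0$. All other points are flat, and $\p_t\psi<0$. Since $\psi\le u$ on the bottom and on the lateral boundary, $u-\psi$ cannot have a negative minimum in the cylinder. Let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:ABP}
If $u\ge0$ is a supersolution of \eqref{ext} in $Q^-_1$ and $u(0,0)\le1$, then
\[
|\{u\le3\}\cap Q^-_1|\ge c_0
\]
for a universal $c_0>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Regularization.} We may replace $u$ by the supersolution $\min\{u,5\}$. Let
\[
u_\eps(x,t)=\min_{(z,s)\in\bar B_{3/4}\times[-3/4,0]}\Big(u(z,s)+\frac{|x-z|^2+(t-s)^2}\eps\Big).
\]
This function is semiconcave in $\R^{n+1}$. For small $\eps$ it is a supersolution of \eqref{ext} in $B_{2/3}\times(-\frac23,0]$, since a test function can be translated to the minimizing point. On $\bar B_{1/2}\times[-\frac12,0]$ we have $0\le u_\eps\uparrow u$, so there the sets $\{u_\eps\le3\}$ decrease to $\{u\le3\}$. It thus suffices to bound their measure from below, and we write $u$ for $u_\eps$.

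\textbf{Step 2: The time direction.} Let $b=16^{p'}$. For $|y|\le\frac1{16}$ and $-\frac12\le t\le0$ define
\[
H(y,t)=\min_{x\in\bar B_{1/2}}\big(u(x,t)+b|x-y|^{p'}\big)-8t.
\]
Then $H$ is continuous, $H(y,-\frac12)\ge4$ and $H(y,0)\le2$. Let $Z$ be the compact set of those $(y,t)$ for which
\[
2\le H(y,t)\le3\quad\text{and}\quad H(y,t)\le H(y,s)\ \text{ for all }s\in[-\tfrac12,t].
\]
Let $\Gamma$ be the compact set of those $(x,t)$ for which $x$ attains the minimum defining $H(y,t)$ for some $(y,t)\in Z$. For such $x,y,t$ we have $t>-\frac12$ and $u(x,t)+b|x-y|^{p'}\le3$. Hence $u(x,t)\le3$ and $|x-y|<\frac14$, and
\[
\varphi(z,s)=H(y,t)+8s-b|z-y|^{p'}
\]
touches $u$ from below at $(x,t)$.

Fix $y$ and let $Z_y=\{t:(y,t)\in Z\}$. By considering the first time at which a given value is attained, we see that $H(y,\cdot)$ maps $Z_y$ onto $[2,3]$. If $t_1<t_2$ belong to $Z_y$, then Lemma \ref{lem:time} with $R=\frac14$ and $h=H(y,t_1)+8t_1$ gives
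\[
0\le H(y,t_1)-H(y,t_2)\le(8+C_0b^{p-1})(t_2-t_1).
\]
So $H(y,\cdot)$ is Lipschitz on $Z_y$ with a universal constant. It follows that $|Z_y|\ge c$, and hence $|Z|\ge c$.

\textbf{Step 3: The space direction.} Denote by $Z^t$ and $\Gamma^t$ the slices at time $t$. By Alexandrov's theorem, for almost every $t$ the function $u$ has a second order expansion in space-time at $(x,t)$ for almost every $x$. Fix such a $t$. At $x\in\Gamma^t$ the semiconcave function $u(\cdot,t)$ is touched from below by a $C^1$ function. It is therefore differentiable at $x$, with $Du=-bp'|x-y|^{p'-2}(x-y)$. Thus $Z^t=\Phi(\Gamma^t)$, where
\[
\Phi(x)=x+(bp')^{1-p}|Du|^{p-2}Du(x,t)
\]
and $\Phi(x)=x$ if $Du(x,t)=0$.

Let $\Gamma_j^t=\Gamma^t\cap\{|Du|\ge1/j\}$. On this set $|x-y|\ge c(j)>0$, so $\varphi$ is smooth near $x$. Together with the semiconcavity this gives
\[
|u(z,t)-u(x,t)-Du(x,t)\cdot(z-x)|\le C(j,\eps)|z-x|^2
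\]
for $x\in\Gamma^t_j$ and $|z-x|\le c(j)/2$. Comparing these expansions at two nearby points $x_1,x_2\in\Gamma_j^t$ on the ball $B_{|x_1-x_2|}(x_1)$, we find that $Du$, and hence $\Phi$, is locally Lipschitz on $\Gamma^t_j$. At almost every point of this set the approximate differential of $\Phi$ is
\[
D\Phi=I+(bp')^{1-p}|Du|^{p-2}\Big(I+(p-2)\frac{Du\otimes Du}{|Du|^2}\Big)D^2u.
\]
The contact condition gives $\p_tu\le8$ and $|Du|^{p-2}D^2u\ge|D\varphi|^{p-2}D^2\varphi\ge-CI$. The equation gives $|Du|^{p-2}\Pm(D^2u)\le\p_tu\le8$. Therefore $|Du|^{p-2}|D^2u|\le C$, and $|\det D\Phi|\le C$ with $C$ independent of $j$ and $\eps$. The area formula yields $|\Phi(\Gamma_j^t)|\le C|\Gamma^t|$.

We let $j\to\infty$ and add the set where $Du=0$, on which $\Phi$ is the identity. This gives $|Z^t|\le C|\Gamma^t|$. Integrating in $t$ we get $|\Gamma|\ge c$, and $u\le3$ on $\Gamma$.
\end{proof}

\section{Propagation of boundedness}

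Assume \eqref{kappa}, and set $G(a)=\lambda\max\{a,0\}+\Lambda\min\{a,0\}$. For a nonincreasing function $f$ of one variable define
\[
\LL f(r)=|f'|^{p-2}G\Big(f''+\frac\kappa rf'\Big)\quad\text{if }f'(r)<0,\qquad\LL f(r)=0\quad\text{if }f'(r)=0.
\]
Let $\psi(x)=f(|x|)$, $r=|x|$ and $e=x/r$, and suppose $f'(r)<0$. Then
\[
D^2\psi=\frac{|f'|}r\big(\kappa\,e\otimes e-(I-e\otimes e)\big)+\Big(f''+\frac\kappa rf'\Big)e\otimes e,
\]
so \eqref{ell} and \eqref{kappa} imply
\begin{equation}\label{radial}
F(D^2\psi,D\psi,x,t)\ge\LL f(r).
\end{equation}
All of this applies to \eqref{ext} with $\kappa=\kappa_0$.

A \emph{profile} is a function on $[0,1]$ of the form $f(r)=g(\ell r)$, where $\ell\ge1$, $\gamma>0$ and
\[
g(s)=\int_s^\ell\zeta(\tau)\tau^{-\gamma-1}d\tau.
\]
It is smooth and nonincreasing, constant near $0$, and positive except at $r=1$. We have $\LL f(r)=\ell^p\LL g(\ell r)$, where $\LL g=0$ on $[0,\frac12]$ and otherwise
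\begin{equation}\label{Lg}
\LL g(s)=s^{-(\gamma+1)(p-1)}G\Big((\gamma+1-\kappa)\frac{\zeta^{p-1}}s-\zeta^{p-2}\zeta'\Big).
\end{equation}
We call $(f,\mu,\nu)$ \emph{admissible} if $f$ is a profile, $\mu,\nu>0$ and
\begin{equation}\label{adm}
\nu f+\mu rf'+\LL f>0\qquad\text{on }[0,1].
\end{equation}
By \eqref{Lg}, the left side is continuous in $(r,p)$. Hence an admissible triple stays admissible for all nearby $p$.

\begin{lemma}\label{lem:profile}
{\rm(a)} For every $p>1$ and $\mu>0$ there is an admissible triple $(f,\mu,\nu)$.

{\rm(b)} If \eqref{range} holds, there is an admissible triple for which $d=\nu/\mu$ satisfies $d(2-p)<p$.
\end{lemma}

\begin{proof}
(a) Take $\ell=1$, and take $\gamma$ so large that $\lambda(\gamma+1-\kappa)>\mu$. Then $\mu rf'+\LL f$ is positive at $r=1$, and hence near $r=1$. Elsewhere $f$ is bounded away from zero, so \eqref{adm} holds for large $\nu$.

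(b) For $p\ge2$ any admissible triple will do. Let $p<2$ and $\beta=p/(2-p)$, so that \eqref{range} reads $\beta+1-\kappa>0$. It suffices to find $\mu_1,\gamma,\ell$ and $0<d<\beta$ such that
\[
E(s):=\mu_1\big(d\,g(s)+sg'(s)\big)+\LL g(s)>0\qquad\text{on }[0,\ell],
\]
for then $(f,\ell^p\mu_1,d\ell^p\mu_1)$ is admissible.

Consider first the limiting values $d=\gamma=\beta$ and $\ell=\infty$. Integration by parts gives
\[
\beta g(s)+sg'(s)=\int_s^\infty\zeta'(\tau)\tau^{-\beta}d\tau,
\]
which is positive for $s<1$ and vanishes at $s=1$. On the other hand $\LL g(1)=\lambda(\beta+1-\kappa)>0$. We can therefore fix $\mu_1$ so large that $E>0$ on $[0,1]$. By continuity, $E>0$ on $[0,1]$ also when $d$ and $\gamma$ are close to $\beta$ and $\ell$ is large. We fix such $d<\beta<\gamma$, chosen so that in addition $\mu_1(1-d/\gamma)<\lambda(\beta+1-\kappa)$.

On $[1,\ell]$ we have $g=(s^{-\gamma}-\ell^{-\gamma})/\gamma$. The number $\omega=\gamma(2-p)-p$ lies in $(0,\gamma)$, and thus
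\begin{align*}
s^\gamma E(s)&=\lambda(\gamma+1-\kappa)s^\omega-\mu_1\Big(1-\frac d\gamma\Big)-\mu_1\frac d\gamma\Big(\frac s\ell\Big)^\gamma\\
&\ge s^\omega\Big(\lambda(\beta+1-\kappa)-\mu_1\Big(1-\frac d\gamma\Big)-\mu_1\ell^{-\omega}\Big).
\end{align*}
This is positive when $\ell$ is large.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $(f,\mu,\nu)$ be admissible, and let $h,R$ be smooth positive functions on $[t_1,t_2]$ with
\begin{equation}\label{ode}
\frac{R'}R\le\mu\,h^{p-2}R^{-p},\qquad\frac{h'}h\le-\nu\,h^{p-2}R^{-p}.
\end{equation}
Let $u\ge0$ be a supersolution of \eqref{maineq} in a domain containing $P=\{|x-x_1|\le R(t),\ t_1\le t\le t_2\}$. If $u(\cdot,t_1)\ge f(0)h(t_1)$ in $\bar B_{R(t_1)}(x_1)$, then
\[
u(x,t)\ge\psi(x,t):=h(t)f\Big(\frac{|x-x_1|}{R(t)}\Big)\qquad\text{in }P.
\]
\end{lemma}

\begin{proof}
If not, $u-\psi$ attains a negative minimum over $P$ at a point with $t>t_1$ and $r:=|x-x_1|/R(t)<1$. There $\psi$, up to a constant, touches $u$ from below. By \eqref{ode} and \eqref{adm},
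\[
\p_t\psi\le h^{p-1}R^{-p}(-\nu f-\mu rf')<h^{p-1}R^{-p}\LL f(r).
\]
If $f'(r)<0$, this contradicts \eqref{radial} and Definition \ref{def:visco}(i). If $f'(r)=0$, the point is flat and $\p_t\psi<0$, which is also impossible.
\end{proof}

The next two lemmas hold for all $p>1$. In their proofs $(f,\mu,\nu)$ is the triple of Lemma \ref{lem:profile}(a) for $\kappa=\kappa_0$ and a fixed universal $\mu\ge4(3/2)^p/p$.

\begin{lemma}\label{lem:expand}
There are universal $d_0>0$ and $c_3\in(0,1)$ such that for each $r\in(0,1]$ and $M>0$ there is a time
\[
0<\tau(r,M)\le\tfrac14\max\big\{M^{2-p},(c_3r^{d_0}M)^{2-p}\big\}
\]
with the following property. Let $t_2=t_1+\tau(r,M)$, and let $u\ge0$ be a supersolution of \eqref{ext} in a domain containing $\bar B_{3/2}(x_1)\times[t_1,t_2]$. If $u(\cdot,t_1)\ge M$ in $\bar B_r(x_1)$, then $u(\cdot,t_2)\ge c_3r^{d_0}M$ in $\bar B_{7/5}(x_1)$.
\end{lemma}

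\begin{proof}
Let $d_0=\nu/\mu$, $c=\min\{1,1/f(0)\}$ and $c_3=c\,(2/3)^{d_0}\min\{\frac12,f(\frac{14}{15})\}$. Put $h=cM(r/R)^{d_0}$, and let $R$ solve $R'=\mu h^{p-2}R^{1-p}$ with $R(t_1)=r$. Then \eqref{ode} holds with equalities. The radius $R$ reaches $\frac32$ after the time
\[
\tau(r,M)=\frac1\mu\int_r^{3/2}h^{2-p}R^{p-1}dR.
\]
Until then $c_3r^{d_0}M\le h\le M$, which gives the bound on $\tau$. Now apply Lemma \ref{lem:barrier}.
\end{proof}

\begin{lemma}\label{lem:unit}
For each $\delta\in(0,1]$ there are $A_\delta\ge1$ and $m_\delta\in(0,1)$, depending only on $\delta$ and universal constants, with the following property. Let $\frac14\le t_2-t_1\le3$, and let $u\ge0$ be a supersolution of \eqref{ext} in a domain containing $\bar B_{3/2}(x_1)\times[t_1,t_2]$. If $u(\cdot,t_1)\ge A_\delta$ in $\bar B_\delta(x_1)$, then $u(\cdot,t_2)>m_\delta$ in $\bar B_{4/3}(x_1)$.
\end{lemma}

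\begin{proof}
A constant radius $R$ and the function $h=h_0e^{-\nu R^{-p}(t-t')}$ satisfy \eqref{ode} as long as $h^{p-2}\le1$.

If $p\le2$, take $R=\delta$, $t'=t_1$, $h_0=e^{3\nu\delta^{-p}}\max\{1,1/f(\frac12)\}$ and $A_\delta=f(0)h_0$. Then $h\ge1$ on $[t_1,t_2]$, and Lemma \ref{lem:barrier} gives $u\ge1$ in $\bar B_{\delta/2}(x_1)\times[t_1,t_2]$. Since $\tau(\frac\delta2,1)\le\frac14$, we conclude by applying Lemma \ref{lem:expand} at the time $t_2-\tau(\frac\delta2,1)$.

If $p>2$, we perform the two steps in the opposite order. Let $A_\delta=1/(c_3\delta^{d_0})$. By Lemma \ref{lem:expand}, $u(\cdot,t')\ge1$ in $\bar B_{7/5}(x_1)$ at a time $t'\in(t_1,t_1+\frac14]$. Lemma \ref{lem:barrier} with $R=\frac75$ and $h_0=\min\{1,1/f(0)\}$ then gives $u(\cdot,t_2)\ge h_0e^{-3\nu}f(\frac{20}{21})$ in $\bar B_{4/3}(x_1)$.
\end{proof}

Under the assumption \eqref{range}, we fix $d$ as in Lemma \ref{lem:profile}(b) and set
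\[
\sigma=p-d(2-p)>0.
\]

\begin{prop}\label{prop:propagation}
Assume \eqref{range}. There are universal $m_0\in(0,1)$ and $L_0>1$ such that, if $u\ge0$ is a supersolution of \eqref{maineq} in $Q_3^-$ with $u(0,0)\le m_0$, then
\[
\min_{\bar B_r(x_1)}u(\cdot,t_1)\le L_0r^{-d}\qquad\text{for all }(x_1,t_1)\in\bar B_{5/4}\times[-\tfrac52,-\tfrac34]\text{ and }0<r\le1.
\]
\end{prop}

\begin{proof}
Let $(f,\mu,\nu)$ be the triple of Lemma \ref{lem:profile}(b). Define $\delta$ by $\delta^\sigma=\min\{\sigma\mu/4,\frac12\}$, and let $a=A_{\delta/2}\max\{1,1/f(\frac12)\}\ge1$. It suffices to prove the bound for $r\le\delta$ with $af(0)$ in place of $L_0$, since the general case then follows with $L_0=af(0)\delta^{-d}$.

Suppose that $u(\cdot,t_1)>af(0)r^{-d}$ in $\bar B_r(x_1)$ for some $r\le\delta$. The functions defined by
\[
R(t)^\sigma=r^\sigma+\sigma\mu a^{p-2}(t-t_1),\qquad h=aR^{-d}
\]
satisfy \eqref{ode} with equalities. By Lemma \ref{lem:barrier},
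\begin{equation}\label{core}
u(\cdot,t)\ge A_{\delta/2}\ge1\ \text{ in }\bar B_{R(t)/2}(x_1)\qquad\text{whenever }t_1\le t\le0\text{ and }R(t)\le1.
\end{equation}
If $R(t')=\delta$ for some $t'\in[t_1,-\frac14]$, then Lemma \ref{lem:unit} gives $u(0,0)>m_{\delta/2}$.

Otherwise $R(-\frac14)<\delta$. Define $\delta_1$ by $\delta_1^\sigma=\sigma\mu a^{p-2}/2$. Since $t_1\le-\frac34$, we have $\delta_1\le R(-\frac14)<\delta$. By the choice of $\delta$ this forces $a^{p-2}<\frac12$, so $p<2$. Moreover $R(0)^\sigma=R(-\frac14)^\sigma+\delta_1^\sigma/2<1$. Hence \eqref{core} gives $u\ge1$ in $\bar B_{\delta_1/2}(x_1)\times[-\frac14,0]$. Lemma \ref{lem:expand}, applied at the time $-\tau(\delta_1/2,1)\ge-\frac14$, yields $u(0,0)\ge c_3(\delta_1/2)^{d_0}$.

In both cases we have a contradiction if $m_0$ is small enough.
\end{proof}

\section{Weak Harnack}

Until the proof of Theorem \ref{thm:weak}, the exponent $p>1$ is again arbitrary.

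\begin{lemma}\label{lem:growth}
There are universal $m_1\in(0,1)$, $L>1$ and $c_4>0$ such that, if $u\ge0$ is a supersolution of \eqref{ext} in $B_2\times(0,1]$ with $\min_{\bar B_1}u(\cdot,1)\le m_1$, then
\[
\big|\{u\le Lm_1\}\cap\big(\bar B_{1/4}\times[\tfrac14,\tfrac12]\big)\big|\ge c_4.
\]
\end{lemma}

\begin{proof}
Let $m_1=m_{1/8}$ and $A=A_{1/8}$. By Lemma \ref{lem:unit} there is $\bar x\in\bar B_{1/8}$ with $u(\bar x,\frac12)<A$. Choose a universal $r\le\frac18$ with $A^{2-p}r^p\le\frac14$, and apply Lemma \ref{lem:ABP} to $A^{-1}u(\bar x+rx,\frac12+A^{2-p}r^pt)$. The claim follows with $L=3A/m_1$.
\end{proof}

\begin{prop}\label{prop:ball}
There are universal $c_5\in(0,1)$ and $N_0>0$ with the following property. Let $u\ge0$ be a supersolution of \eqref{ext} in $B_2\times(0,2]$ such that
\[
\big|\{u>1\}\cap\big(B_1\times(0,1)\big)\big|\ge\chi|B_1|
\]
for some $\chi\in(0,1]$, and let $\eta=c_5\chi^{N_0}$. Then there is $(x_1,t_1)\in B_{5/4}\times(0,\frac54)$ such that $u(\cdot,t_1)\ge\eta$ in $\bar B_\eta(x_1)$.
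\end{prop}

\begin{proof}
Let $K\ge1$ be an integer. For $0\le k\le K$ set
\[
\ell_k=L^{k-K},\qquad\theta_k=(\ell_k/m_1)^{2-p},\qquad s_k=1+\frac{K-k}{4K},\qquad D_k=B_{s_k}\times(0,s_k),
\]
and $G_k=\{u>\ell_k\}$. Let $\gamma=\frac1{8L}(m_1/L)^{|2-p|}$ and $\bar\rho=\gamma^K$. Since $\theta_k\le(L/m_1)^{K|2-p|}$, we have
\begin{equation}\label{small}
\bar\rho\le\ell_0,\qquad\bar\rho\le\frac1{4K},\qquad\theta_k\bar\rho^{\,p}\le\frac1{4K}.
\end{equation}
We claim that if
\begin{equation}\label{noball}
\min_{\bar B_{\bar\rho}(x)}u(\cdot,t)\le\bar\rho\qquad\text{for every }(x,t)\in D_0,
\end{equation}
then $|G_K\cap D_K|\le q^K|D_0|$ for a universal $q\in(0,1)$. The claim implies the proposition. Indeed, let $K\ge1$ be the smallest integer with $q^K|D_0|<\chi|B_1|$. Then \eqref{noball} must fail, and $\gamma^K\ge c_5\chi^{N_0}$ with $N_0=\log\gamma/\log q$.

Assume \eqref{noball}, and let $k<K$ and $(x_0,t_0)\in G_k\cap D_{k+1}$. Consider the set of $\rho\in[0,\bar\rho]$ such that
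\[
\min_{\bar B_\rho(x_0)}u(\cdot,t_0+\theta_k\rho^p)\le\ell_k.
\]
It is closed by lower semicontinuity, it contains $\bar\rho$ by \eqref{small} and \eqref{noball}, and it does not contain $0$. Let $\rho>0$ be its smallest element, and put
\[
S=\bar B_{\rho/4}(x_0)\times\big[t_0+\tfrac14\theta_k\rho^p,\ t_0+\tfrac12\theta_k\rho^p\big].
\]
By \eqref{small} we have $S\subset D_k$. Every time occurring in $S$ has the form $t_0+\theta_kr^p$ with $\rho/4\le r<\rho$, so the minimality of $\rho$ gives $S\subset G_k$. We apply Lemma \ref{lem:growth} to $(m_1/\ell_k)\,u(x_0+\rho x,t_0+\theta_k\rho^pt)$ and obtain $|S\setminus G_{k+1}|\ge c_4\theta_k\rho^{n+p}$. Thus the cylinder $\mathcal C=(x_0,t_0)+Q_\rho(\theta_k)$, which contains $S$, satisfies
\[
\big|\mathcal C\cap D_k\cap(G_k\setminus G_{k+1})\big|\ge c|\mathcal C|.
\]

These cylinders are balls in the metric $\max\{|x-y|,(|t-s|/\theta_k)^{1/p}\}$. By the Vitali covering lemma there is a disjoint subfamily whose fivefold dilates cover $G_k\cap D_{k+1}$. Hence
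\[
|G_k\cap D_{k+1}|\le C\big|D_k\cap(G_k\setminus G_{k+1})\big|.
\]
Let $a_k=|G_k\cap D_k|$. The left side is at least $a_{k+1}$ and the right side is at most $C(a_k-a_{k+1})$. Therefore $a_{k+1}\le qa_k$ with $q=C/(C+1)$, and the claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:weak}}]
Let $c=m_0$. By Remark \ref{rem:scaling} with $r=\rho$ and $M=u(x_0,t_0)/m_0$, we may assume that $u$ is a supersolution in $Q^-_3$, that $u(0,0)=m_0$ and that $Q=B_1\times(-2,-1]$. Let $s\ge1$ be such that $\{u>s\}\cap Q$ has positive measure, and put
\[
r=\tfrac18\min\{1,s^{-(2-p)/p}\},\qquad\tau=s^{2-p}r^p\le\tfrac18.
\]
Up to a null set, $Q$ can be covered by cylinders $B_r(y_i)\times(t_i,t_i+\tau)$ with $y_i\in B_1$ and $t_i\in[-2,-1]$, whose measures add up to at most $C$. In one of them $\{u>s\}$ has density at least $\chi=|\{u>s\}\cap Q|/C$.

We apply Proposition \ref{prop:ball} to $s^{-1}u(y_i+rx,t_i+\tau t)$. With $\eta=c_5\chi^{N_0}$, it gives a point $(\bar x,\bar t)\in\bar B_{5/4}\times[-2,-\frac34]$ such that $u(\cdot,\bar t)\ge\eta s$ in $\bar B_{\eta r}(\bar x)$. By Proposition \ref{prop:propagation}, $\eta s\le L_0(\eta r)^{-d}$, that is,
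\[
\eta^{1+d}\le L_0s^{-1}r^{-d}=8^dL_0\,s^{-\min\{1,\sigma/p\}}.
\]
Hence $|\{u>s\}\cap Q|\le Cs^{-2\eps}$ for all $s\ge1$, with a universal $\eps>0$. Integrating in $s$ gives $\int_Qu^\eps\le C$, which proves the theorem.
\end{proof}

\section{Harnack inequality}\label{s:harnack}

In this section we assume \eqref{range}. We use the blow-up argument of Krylov and Safonov, in the form found in \cite{cc,AJ}.

\begin{lemma}\label{lem:blowup}
There are universal $K,M_1>1$ with the following property. Let $u\ge0$ be a solution of \eqref{maineq} in $Q^-_3$ with $u(0,0)\le m_0$. Let $(x_0,t_0)\in\bar B_{6/5}\times[-\frac94,-1]$ and $u(x_0,t_0)=6M$ with $M\ge M_1$, and put $r=KM^{-1/d}$. Then $u>7M$ at some point of $(x_0,t_0)+Q^-_r(M^{2-p})$.
\end{lemma}

\begin{proof}
The duration of this cylinder is $\tau=M^{2-p}r^p=K^pM^{-\sigma/d}$. Once $K$ is fixed, we choose $M_1$ so large that $r\le\frac1{40}$ and $\tau\le\frac14$. Then $v(x,t)=M^{-1}u(x_0+rx,t_0+\tau t)$ is defined in $B_2\times(-1,1]$.

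If the claim fails, then $7-v$ is a nonnegative supersolution of \eqref{ext} in $Q^-_1$ which equals $1$ at the origin. By Lemma \ref{lem:ABP}, $|\{v\ge4\}\cap Q^-_1|\ge c_0$. We apply Proposition \ref{prop:ball} to $v(x,t-1)$. It gives a universal $\eta>0$, independent of $K$, and a point $(\bar x,\bar t)\in\bar B_{5/4}\times[-\frac52,-\frac34]$ such that $u(\cdot,\bar t)\ge\eta M$ in $\bar B_{\eta r}(\bar x)$. Proposition \ref{prop:propagation} now yields
\[
\eta M\le L_0(\eta r)^{-d}=L_0\eta^{-d}K^{-d}M,
\]
which is false if $K^d>L_0\eta^{-1-d}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:harnack}}]
We first show that there is a universal $C_1>1$ such that every solution $u\ge0$ in $Q^-_3$ satisfies
\begin{equation}\label{sup}
u(0,0)\le m_0\quad\Longrightarrow\quad u\le C_1\ \text{ in }\bar B_{9/8}\times[-2,-1].
\end{equation}
Since $\sigma>0$, we can choose $M_2\ge M_1$ so large that
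\[
\sum_{j\ge0}K\big((\tfrac76)^jM_2\big)^{-1/d}\le\frac1{20},\qquad\sum_{j\ge0}K^p\big((\tfrac76)^jM_2\big)^{-\sigma/d}\le\frac14.
\]
Let $C_1=6M_2$, and suppose that $u>C_1$ at a point of $\bar B_{9/8}\times[-2,-1]$. Repeated use of Lemma \ref{lem:blowup} produces points $(x_j,t_j)$ with $u(x_j,t_j)\ge(\frac76)^jC_1$. By the choice of $M_2$ they all remain in $\bar B_{6/5}\times[-\frac94,-1]$. This contradicts the continuity of $u$ and proves \eqref{sup}. After scaling, \eqref{sup} gives the first estimate of the theorem with $c_1=m_0$.

For the second estimate let $c_2=2C_1$. We may assume that $(x_0,t_0)=(0,0)$, $\rho=1$ and $u(0,0)=m_0$. Then $\theta_2=M^{2-p}$ with $M=m_0/(2C_1)$. Suppose that $u(x_1,t_1)\le Mm_0$ at some $(x_1,t_1)\in Q^+=B_1\times[\theta_2,2\theta_2)$. Since $3^p+1\le4^p$, the function $v(x,t)=M^{-1}u(x_1+x,t_1+\theta_2t)$ is a solution in $Q^-_3$, and $v(0,0)\le m_0$. The point $(-x_1,-t_1/\theta_2)$ lies in $B_1\times[-2,-1]$. So \eqref{sup} gives $m_0=u(0,0)\le C_1M=m_0/2$, a contradiction. Hence $u>Mu(0,0)$ in $Q^+$.
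\end{proof}

\section{H\"older continuity and elliptic Harnack}

Throughout this section $1<p<2$. The condition \eqref{range} is needed only for Theorem \ref{thm:elliptic}.

\begin{lemma}\label{lem:osc}
There is a universal $\delta\in(0,1)$ such that every solution of \eqref{maineq} in $Q^-_3$ with $0\le u\le1$ satisfies $\osc_{Q^-_\delta}u\le1-\delta$.
\end{lemma}

\begin{proof}
Let $\eta$ be given by Proposition \ref{prop:ball} for $\chi=\frac12$, and let $k=A_\eta/\eta\ge1$, with $A_\eta$ from Lemma \ref{lem:unit}. For $s\in[0,2]$ define
\[
t(s)=-\frac{4^{p-2}}ke^{-ks}\in(-1,0),\qquad h(s)=\big(k|t(s)|\big)^{\frac1{2-p}}.
\]
Then $0<h\le\frac14$, $h'<0$ and $t'=h^{2-p}$. Both $u$ and $1-u$ are nonnegative supersolutions of \eqref{ext}, and this is all we use. We may therefore assume that $u(x,t(s))\ge\frac12$ on at least half of the set $B_1\times(0,1)$ of points $(x,s)$.

We claim that $w(x,s)=u(x,t(s))/h(s)$ is a supersolution of \eqref{ext} in $B_2\times(0,2]$. If $\varphi$ touches $w$ from below, then the function $\tilde\varphi$ defined by $\tilde\varphi(x,t(s))=h(s)\varphi(x,s)$ touches $u$ from below. At the contact point $\varphi\ge0$, so
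\[
\p_t\tilde\varphi=h^{p-2}(h'\varphi+h\,\p_s\varphi)\le h^{p-1}\p_s\varphi.
\]
The second order term of \eqref{ext} for $\tilde\varphi$ is $h^{p-1}$ times that for $\varphi$, and condition (i) follows. Condition (ii) follows from the same inequality, since $h(s)(g(s)-K|x-x_0|^q)\ge h(s)g(s)-K|x-x_0|^q$.

Now $w\ge2$ on half of $B_1\times(0,1)$. By Proposition \ref{prop:ball} there are $x_1\in B_{5/4}$ and $t_1=t(s_1)$, with $0<s_1<2$, such that
\[
u(\cdot,t_1)\ge\eta\big(k|t_1|\big)^{\frac1{2-p}}\ge A_\eta M\quad\text{in }\bar B_\eta(x_1),\qquad\text{where }M=|t_1|^{\frac1{2-p}}.
\]
Here we used $k^{1/(2-p)}\ge k$. We apply Lemma \ref{lem:unit} to $M^{-1}u(x,|t_1|t)$, with initial time $-1$ and any final time in $[-\frac12,0]$. Since $\bar B_{1/12}\subset\bar B_{4/3}(x_1)$, we obtain
\[
u\ge m_\eta M\qquad\text{in }\bar B_{1/12}\times[t_1/2,0].
\]
As $|t_1|\ge|t(2)|$, which is a universal positive number, the lemma follows.
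\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:holder}}]
We may assume that $(x_0,t_0)=(0,0)$ and $\rho=\omega=1$. Let $z\in Q^-_1$, so that $z+Q^-_3\subset Q^-_4$. Put $r_j=(\delta/3)^j$ and $\omega_j=(1-\delta)^j$. Since $p<2$, we have $Q^-_{3r_{j+1}}(\omega_{j+1}^{2-p})\subset Q^-_{\delta r_j}(\omega_j^{2-p})$. Lemma \ref{lem:osc}, applied after subtracting a constant and scaling, gives by induction
\[
\osc_{z+Q^-_{3r_j}(\omega_j^{2-p})}u\le\omega_j.
\]
This cylinder contains $z+Q^-_{r_j\omega_j}$. Choosing $z$ to be the later of two given points, we obtain the H\"older estimate with $\alpha=\log(1-\delta)/\log(\delta(1-\delta)/3)$.

Now assume $0\le u\le1$, and let $x_1\in B_{1/2}$ with $s=u(x_1,0)>0$. By the H\"older estimate, $u\ge s/2$ in $\bar B_r(x_1)\times[-r^p,0]$ for $r=cs^{1/\alpha}$, with a universal $c\le\frac14$. Let $M=r^{p/(2-p)}$. Then $M\le r\le s/2$ and $\tau(r,M)\le M^{2-p}=r^p$. Lemma \ref{lem:expand}, applied at the time $-\tau(r,M)$, gives
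\[
u(\cdot,0)\ge c_3\,r^{\,d_0+p/(2-p)}\qquad\text{in }\bar B_{7/5}(x_1)\supset B_{1/2}.
\]
Thus $\inf_{B_{1/2}}u(\cdot,0)\ge cs^{N}$ for a universal $N$. The second estimate follows after decreasing $\alpha$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:elliptic}}]
\textbf{Step 1: The upper bound.} Let $0\le T\le1$, and let $u\ge0$ be a solution in $B_3\times(-3^p,T]$ with $u(0,0)\le m_0$. We claim that
\begin{equation}\label{sup2}
u\le C_2\qquad\text{in }\bar B_1\times[-2,T]
\end{equation}
for a universal $C_2>1$. By \eqref{sup} we only need to consider $t\ge-1$. For $1\le r\le\frac98$ let
\[
S(r)=\max\Big\{C_1,\ \max_{\bar B_r\times[-1,T]}u\Big\}.
\]
Let $1\le r<R\le\frac98$ and $y\in\bar B_r$. We apply Lemma \ref{lem:time} to $S(R)-u$ in $\bar B_{R-r}(y)\times[-1,T]$, with $h=S(R)-C_1$ and $b=S(R)(R-r)^{-p'}$. The initial condition holds by \eqref{sup}. Evaluating at $x=y$, and using Young's inequality with $p-1<1$, we get
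\[
S(r)\le C_1+2C_0S(R)^{p-1}(R-r)^{-p}\le\tfrac12S(R)+C(R-r)^{-\frac p{2-p}}.
\]
We iterate along the radii $1+\frac18(1-q^j)$, where $q\in(0,1)$ satisfies $q^{p/(2-p)}>\frac12$. Since $S(\frac98)<\infty$, this gives $S(1)\le C_2$, and \eqref{sup2} follows.

\textbf{Step 2: The lower bound.} After scaling and restricting the time interval, $u$ is a solution in $B_4\times(-4^p,T]$ with $0\le T\le1$ and $u(0,0)=m_0$. By \eqref{sup2} and Theorem \ref{thm:holder}, there is a universal $\sigma_0\in(0,1)$ such that $u(0,t)\ge m_0/2$ whenever $|t|\le\sigma_0$ and $t\le T$.

Let $M=m_0/(4C_2)<1$, and suppose that $u(x_1,t_1)\le Mm_0$ for some $x_1\in B_1$ and $t_1\le T$ with $|t_1|\le\sigma_0$. As $M^{2-p}\le1$, the function $M^{-1}u(x_1+x,t_1+M^{2-p}t)$ is a solution in $Q^-_3$, and its value at the origin is at most $m_0$. Applying \eqref{sup2} to it with $T=0$, we get $u(0,t_1)\le C_2M=m_0/4$, a contradiction. Hence $Mm_0<u\le C_2$ in $Q_1(\sigma_0)\cap\{t\le T\}$, which proves the theorem.
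\end{proof}

\end{document}
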